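# Entry into small contrast at the optimal scale in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a stationary, possibly nonsymmetric coefficient field with unit range of dependence and ellipticity ratio $\Pi$. Armstrong, Kuusi and Loher proved that its annealed coarse-grained contrast $\Theta$ is close to one on cubes of side $L\ge(2+\Pi)^C$, with an unspecified exponent $C$. We show that in every dimension $d\ge3$ the optimal exponent is $1$. More precisely, $\Theta-1\le C(d,\delta)\,\Pi L^{-1+\delta}$ at all scales, while a periodic example has $\Theta-1\ge c\,\Pi L^{-1}$.

## 1. Results

Let $a:\mathbb R^d\to\mathbb R^{d\times d}$ be a random field satisfying the following assumptions.

- **(A1)** Its law is invariant under $\mathbb Z^d$-translations.
- **(A2)** Its restrictions to sets at distance at least $1$ are independent.
- **(A3)** $e\cdot ae\ge\lambda|e|^2$ and $e\cdot a^{-1}e\ge\Lambda^{-1}|e|^2$ for all $e\in\mathbb R^d$.

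Put $\Pi=\Lambda/\lambda$ and $\square_m=(-3^m/2,3^m/2)^d$. We write $(F)_U$ for the average of $F$ over $U$, and $|v|_A^2=v\cdot Av$.

Split $a=s+h$ into symmetric and skew parts, and define a symmetric $2d\times2d$ field $\mathbf A$ by
$$|(p,g)|_{\mathbf A}^2=|p|_s^2+|g-hp|_{s^{-1}}^2. \tag{1.1}$$
The coarse-grained matrix $\mathbf A(U)$ of [AK, AKL] is given by
$$|P|^2_{\mathbf A(U)}=\min\big\{(|P+(\nabla w,g)|_{\mathbf A}^2)_U:\ w\in H^1_0(U),\ g\perp\nabla H^1(U)\big\}.\tag{1.2}$$
Every positive definite quadratic form on $\mathbb R^{2d}$ can be written uniquely as
$$|p|_{\mathsf s}^2+|g-\mathsf kp|^2_{\mathsf s_*^{-1}}.\tag{1.3}$$
Take $\mathsf s,\mathsf s_*,\mathsf k$ to be the matrices of $\mathbb E\mathbf A(\square_m)$. The annealed contrast is
$$\Theta_m=\min_{\mathsf h\text{ skew}}\big|\mathsf s_*^{-1/2}\big(\mathsf s+(\mathsf k-\mathsf h)^t\mathsf s_*^{-1}(\mathsf k-\mathsf h)\big)\mathsf s_*^{-1/2}\big|.$$

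**Previous results.** Armstrong and Kuusi [AK] proved that $\Theta_m\le1+\sigma$ once $3^m\ge\exp(C\log^2(2+\Pi))$. The best previous bound is due to Armstrong, Kuusi and Loher [AKL, Theorems A and B]. They show that $3^m\ge(2+\Pi)^{C(\sigma,d)}$ suffices, and that beyond a polynomial length $\Theta_m-1$ decays with some exponent $\kappa(d)>0$. Neither exponent is specified. For symmetric $a$ and fixed $\Pi$, the rate $3^{-(1-\delta)m}$ is proved in [AKM1], without tracking the dependence on $\Pi$.

We determine both exponents.

**Theorem 1.** *Let $d\ge3$ and $\delta>0$. There is $C(d,\delta)$ such that, under (A1)–(A3),*
$$\Theta_m-1\le C\,\Pi\,3^{-(1-\delta)m}\qquad\text{for every integer } m\ge0.$$
*In particular, for $\sigma\in(0,1]$ we have $\Theta_m\le1+\sigma$ whenever $3^m\ge C(d,\delta)(\Pi/\sigma)^{1+\delta}$.*

**Theorem 2.** *For every $\Pi\ge\Pi_0(d)$ there is a scalar field satisfying (A1)–(A3) with $\Theta_m-1\ge c(d)\,\Pi\,3^{-m}$ for every $m\ge0$.*

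The worst-case entry length is therefore $(\Pi/\sigma)^{1+o(1)}$.

**Scope.** For $d\ge3$, Theorem 1 covers the uniformly elliptic case of [AKL], which is the case $\gamma=0$ of their coarse ellipticity hypothesis. No symmetry, isotropy or functional inequality is assumed. For their motivating example, critical continuum percolation with conductivities $1$ and $\lambda$, the bound on the entry length becomes $O(\lambda^{-1-\delta})$. We do not treat $d=2$ or $\gamma>0$.

**Method and credit.** We turn the contrast on gradually, through the powers $\mathbf A^t$. At each step the contrast grows by a factor $q^2$ and the length by $q^{2+\varepsilon}$. The earlier steps supply bounds that are just strong enough for a div–curl lemma. The accuracy lost at each step is recovered by a variance estimate. For this we insert thin corridors that make blocks independent, and bound the influence of each block by its capacity.

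Adapted geometries, multiscale div–curl estimates and Whitney decompositions are central in [AK, AKL]. Variance bounds from the maximum principle in $d\ge3$ go back to Yurinskii [Y] and Boivin [B]. A related use of annuli in an Efron–Stein argument appears in [DW]. The bootstrap in Section 9 follows ideas of [AKM2, GO]. The proofs below rely only on classical results.

## 2. Preliminaries

**Algebra.** Let $\mathbf R(p,g)=(g,p)$ and $\langle P,P'\rangle=P\cdot\mathbf RP'$. In the representation (1.3), the map $\mathbf A\mapsto\mathbf R\mathbf A^{-1}\mathbf R$ sends $(\mathsf s,\mathsf s_*,\mathsf k)$ to $(\mathsf s_*,\mathsf s,-\mathsf k^t)$. Hence a positive matrix has the form (1.1) exactly when $\mathbf R\mathbf A\mathbf R=\mathbf A^{-1}$. This property passes to real powers of $\mathbf A$. It implies
$$|\langle P,P'\rangle|\le|P|_{\mathbf A}|P'|_{\mathbf A},\qquad|\mathbf R\mathbf AP|_{\mathbf A}=|P|_{\mathbf A},$$
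and it shows that $\mathbf A\le M\mathbf I$ forces $\mathbf A\ge M^{-1}\mathbf I$.

The map $\mathbf R\mathbf A$ equals $+1$ on vectors $(p,ap)$ and $-1$ on vectors $(p,-a^tp)$. Both vectors have squared $\mathbf A$-norm $2|p|_s^2$.

**Pairs and correctors.** A *pair* is a field $X=(\nabla u,g)$ with $u\in H^1$ and $g,\nabla\cdot g\in L^2$ (locally, if the domain is unbounded). Write $\operatorname{div}X=\nabla\cdot g$. A pair is *solenoidal* if $\operatorname{div}X=0$. It is *harmonic* if both $X$ and $\mathbf R\mathbf AX$ are solenoidal pairs.

For a $\mathbb Z^d$-stationary field $F$, put $\mathbb MF=\mathbb E(F)_{\square_0}$. If $F\ge0$, then $\mathbb E(F)_V$ is comparable to $\mathbb MF$ for every ellipsoid $V$ containing a ball of radius $2d$.

We recall the classical qualitative theory [JKO, Chapter 7]. Let $\bar a$ be the homogenized matrix and let $\mathbf B$ be associated with it by (1.1). The correctors of $a$ and $a^t$ give stationary harmonic pairs $(\nabla u,a\nabla u)$ and $(\nabla u^*,-a^t\nabla u^*)$ with means $(p,\bar ap)$ and $(p,-\bar a^tp)$. By linearity we obtain stationary harmonic pairs $Y_P$ with
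$$\mathbb MY_P=P,\qquad\mathbf R\mathbf AY_P=Y_{\mathbf R\mathbf BP}.$$
Square integrable stationary solenoidal pairs satisfy
$$\mathbb M\langle X,X'\rangle=\langle\mathbb MX,\mathbb MX'\rangle.\tag{2.1}$$
Consequently $|P|_{\mathbf B}^2=\mathbb M|Y_P|_{\mathbf A}^2$ is the least energy of such a pair with mean $P$. In particular, $\mathbf A\le c\mathbf A'$ implies $\mathbf B\le c\mathbf B'$.

**The defect of a cube.** For $U=\square_m$, set
$$D_P(U)=\sup\big\{(\langle Y_P-P,X\rangle)_U^2:\ X\text{ solenoidal},\ (|X|^2_{\mathbf A})_U\le1\big\}.$$
The dual form of (1.2) is
$$|P|^2_{\mathbf A(U)}=\max_{X\text{ solenoidal}}\big(2\langle P,X\rangle-|X|_{\mathbf A}^2\big)_U.$$
Substitute $X=\mathbf R\mathbf AY_P+X'$ and maximize over $X'$. This gives
$$|P|^2_{\mathbf A(U)}=(2P\cdot\mathbf AY_P-|Y_P|^2_{\mathbf A})_U+D_P(U),$$
and therefore
$$|P|^2_{\mathbb E\mathbf A(U)}=|P|_{\mathbf B}^2+\mathbb ED_P(U).\tag{2.2}$$
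Applying $\mathbf R\mathbf A$ to the maximizers $X$ and $X'$ also gives a decomposition on $U$:
$$Y_P=Z+Z',\qquad(|Z|_{\mathbf A}^2)_U=|P|^2_{\mathbf A(U)},\qquad(|Z'|^2_{\mathbf A})_U=D_P(U).\tag{2.3}$$

Sections 3–9 prove the following statement.

**Proposition 3.** *Let $d\ge3$, $\varepsilon\in(0,1)$ and $L=3^m$. Assume (A1), (A2) and $\mathbf A\le M\mathbf I$, where $M^2\le L$. Then*
$$\mathbb E\mathbf A(\square_m)\le\big(1+C(d,\varepsilon)M^2L^{\varepsilon-1}\big)\mathbf B.$$

**Proof of Theorem 1.** Suppose $\mathbb E\mathbf A(\square_m)\le\mu\mathbf B'$, where $\mathbf B'$ has the form (1.1) with parts $s',h'$. Testing on $(p,h'p)$ and $(0,g)$ gives
$$\mathsf s+(\mathsf k-h')^t\mathsf s_*^{-1}(\mathsf k-h')\le\mu s'\le\mu^2\mathsf s_*,$$
so $\Theta_m\le\mu^2$.

Multiplying $a$ by a constant does not change $\Theta_m$, so assume $\lambda\Lambda=1$. Assumption (A3) says that $s^{-1}\le\lambda^{-1}$ and $s+h^ts^{-1}h\le\Lambda$. Thus $\mathbf A\le M_*\mathbf I$ with $M_*=2\sqrt\Pi$.

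Let $M=\min(M_*,\sqrt L)$, and choose $t\in[0,1]$ with $M_*^t=M$. Apply Proposition 3 to the power $\mathbf A^t$, and use $\mathbf A\le(M_*/M)\mathbf A^t$. We obtain
$$\Theta_m\le(M_*/M)^2\big(1+CM^2L^{\varepsilon-1}\big)^2\le1+C\Pi L^{2\varepsilon-1}.$$
Since $\varepsilon$ is arbitrary, both assertions follow. ∎

## 3. Interpolation in the contrast

**Parameters.** In the setting of Proposition 3, put
$$n=\lceil100d/\varepsilon\rceil,\qquad n_i=n^i,\qquad J=n^6,$$
and define $q$ by $L=q^{(2+\varepsilon)(J+1)}$. Note that $\varepsilon n_1\ge300$ and $\varepsilon n_{i+1}\ge100d\,n_i$.

Constants in $\lesssim$ and $O(1)$ depend only on $d$ and $\varepsilon$. So does $J$, and hence sums over $j\le J$ and constants accumulated over $J$ induction steps are harmless. We may assume that $q$ is large, since $\mathbf A(U)\le M^2\mathbf B$ settles the case of bounded $L$.

A quantity is *negligible* if it is at most $C(b,d,\varepsilon)q^{-b}$ for every $b$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. All such statements are uniform in base points.

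**The fields.** Let $N$ be the least positive integer with $q^N\ge M$. Set
$$J_0=N+2n_5,\qquad\mathbf A_j=\mathbf A^{\min\{1,(j-2n_5)_+/N\}},\qquad M_j=q^{(j-2n_5)_+}.$$
Each $\mathbf A_j$ comes from a field $a_j=s_j+h_j$ satisfying (A1) and (A2). Denote its homogenized objects by $\bar a_j=\bar s_j+\bar h_j$, $\mathbf B_j$ and $Y_P^j$.

We have $\mathbf A_j=\mathbf I$ for $j\le2n_5$ and $\mathbf A_j=\mathbf A$ for $j\ge J_0$. Moreover,
$$M_j^{-1}\mathbf I\le\mathbf A_j\le M_j\mathbf I,\qquad q^{-1}\mathbf A_j\le\mathbf A_{j+1}\le q\mathbf A_j.$$
The same inequalities hold for $\mathbf B_j$. They also hold for $\bar s_j$, because $|p|^2_{\bar s_j}=\min_g|(p,g)|^2_{\mathbf B_j}$.

**The geometry.** Define
$$\ell_j=q^{(2+\varepsilon)j},\qquad T_j=\ell_j^2/|\bar s_j|,\qquad E_j=(T_j\bar s_j)^{1/2}B_1,\qquad c_j=|E_j|/T_j.$$
The ellipsoid $E_j$ has largest semiaxis $\ell_j$, and $E_0=B_1$. The number $c_j$ plays the role of its capacity. The comparisons above give
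$$q^{3+2\varepsilon}\le T_{j+1}/T_j\le q^7,\qquad qE_j\subset E_{j+1}\subset q^4E_j,\qquad c_{j+1}\ge q^{1+\varepsilon}c_j.\tag{3.1}$$

The last inequality uses $d\ge3$. If $\mu_1\ge\dots\ge\mu_d$ are the eigenvalues of $\bar s_j$, then
$$c_j=|B_1|\,\ell_j\,\sqrt{\mu_{d-1}\mu_d}\prod_{l=2}^{d-2}\sqrt{T_j\mu_l}.$$
When $j$ increases by one, $\ell_j$ gains a factor $q^{2+\varepsilon}$, the next factor loses at most $q$, and the product does not decrease.

For $j\ge J_0$ we also have $E_{j+1}=q^{2+\varepsilon}E_j$ and $T_{j+1}\ge q^4T_j$.

**The kernels.** Fix a smooth even probability density supported in $B_{1/4}$. Let $\chi_j$ be its image under $(T_j\bar s_j)^{1/2}$, and put
$$\kappa_j=\chi_j*\mathbf 1_{\square_0},\qquad\rho_j=\kappa_1*\dots*\kappa_j,\qquad\rho_0=\text{the Dirac mass at }0.$$
For $1\le i\le j$, the density $\kappa_i*\dots*\kappa_j$ is even, supported in $\frac12E_j$, and $\lesssim|E_j|^{-1}$. The factor $\mathbf 1_{\square_0}$ ensures that $\mathbb E[\kappa_j*F(x)]=\mathbb MF$ for stationary $F$ and every $x$.

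**The inductive quantities.** For a pair $X$, put
$$e_j(X)=|X|^2_{\mathbf A_j}+T_j|\operatorname{div}X|^2.$$
Let $j\ge1$ and let $Y$ be a stationary field. Define $K_j(x)$ and $D_j(Y;x)$ as the least constants such that, for all pairs $X$ on $x+E_j$,
$$|\rho_j*X(x)|^2_{\mathbf B_j}\le K_j(x)\,(e_j(X))_{x+E_j},$$
$$|\rho_j*\langle Y-\mathbb MY,X\rangle(x)|^2\le D_j(Y;x)\,(e_j(X))_{x+E_j}.$$
Set
$$\Delta_j^2=\sup_{|P|_{\mathbf B_j}=1}\mathbb MD_j(Y_P^j).$$

The variable $K_j(x)$ depends only on $a|_{x+E_j}$, and $K_j\le q^{O(1)}$ by Jensen's inequality. The map $Y\mapsto D_j(Y;x)^{1/2}$ is a seminorm. Cauchy–Schwarz gives
$$D_j(Y;x)\lesssim(|Y|^2_{\mathbf A_j})_{x+E_j}+|\mathbb MY|^2_{\mathbf B_j}K_j(x),\qquad\mathbb MK_j\lesssim1+\Delta_j^2.\tag{3.2}$$
For the second bound, write $|X|^2_{\mathbf B_j}=\sum_P\langle P,X\rangle^2$ over a $\mathbf B_j$-orthonormal basis, and use $P=Y_P^j-(Y_P^j-P)$.

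**Proposition 4.** *For $1\le j\le J$ we have $\Delta_j\lesssim q^{-50}$, and hence $\mathbb MK_j\lesssim1$.*

We prove this by induction in Section 7, using the estimates of Sections 4–6.

## 4. Bounds with overwhelming probability

**Lemma 5.** *Let $i\ge1$ and let $V$ be a translate of $2E_{i+1}$. Suppose that $F(x)\ge0$ depends only on $a|_{x+E_i}$, and that $\sup_VF\le b$ w.o.p. Then, w.o.p.,*
$$(F)_V\le2\,\mathbb E(F)_V+q^{1/2}b\,|E_i|/|E_{i+1}|.$$

**Proof.** Replace $F$ by $\min(F,b)$. Tile space by boxes comparable to $E_i$. Color them with $O(1)$ colors so that boxes of one color contribute independently to $(F)_V$. Each contribution lies in $[0,b']$, where $b'\lesssim b|E_i|/|E_{i+1}|$.

A sum $Z$ of independent variables in $[0,b']$ satisfies $\mathbb Ee^{Z/b'}\le e^{2\mathbb EZ/b'}$. Hence $\mathbb P[Z>2\mathbb EZ+tb']\le e^{-t}$. Take $t=q^{1/4}$ and sum over the colors. ∎

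**Corridors.** Fix $k\ge1$. Tile space by a grid of boxes whose edges are parallel to the semiaxes of $E_k$ and are $1/d$ times as long. The grid may be shifted arbitrarily. The set $S$ of points within distance $d$ of a face is a *corridor set of level $k$*.

The edges have length at least $q^k/d$. For $1\le i\le k$, the set $S+[-1,1]^d$ therefore occupies a fraction $\lesssim q^{-i}$ of every ball of radius $q^i$. By averaging over such balls, the same holds in every translate of $3E_i$.

Let $a_i^S$ equal the identity on $S$ and $a_i$ elsewhere. Define $\mathbf A_i^S$, $e_i^S$ and $K_i^S$ from this field, keeping $\mathbf B_i$, $T_i$, $E_i$ and $\rho_i$ unchanged.

**Lemma 6.** *Let $k\le J$, and suppose $\mathbb MK_i\lesssim1$ for $1\le i<k$. Let $S$ be empty or a corridor set of level $k$. Then, for every $z$, w.o.p.*
$$\sup_{z+E_k}K_k^S\le q^4.$$

**Proof.** Let $1\le i<k$ and $V=z+2E_{i+1}$. We first show that
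$$\mathbb E(K_i^S)_V\lesssim1.\tag{4.1}$$

Each component of $\mathbf B_i^{1/2}\rho_i*X(x)$ is a linear functional on the Hilbert space of pairs with squared norm $(e_i(X))_{x+E_i}$. Its norm is at most $K_i(x)^{1/2}$. Let $Z_{x,1},\dots,Z_{x,2d}$ be the Riesz representatives, and put
$$\mu(x,y)=\sum_le_i(Z_{x,l})(x+y),\qquad y\in E_i.$$
Then $\mu(\cdot,y)$ is stationary and $(\mu(x,\cdot))_{E_i}\le2dK_i(x)$. Since $e_i\le(1+M_i\mathbf 1_S)e_i^S$, Cauchy–Schwarz gives
$$K_i^S(x)\le\frac1{|E_i|}\int_{E_i}\big(1+M_i\mathbf 1_S(x+y)\big)\mu(x,y)\,dy.$$
For each $y$, at most $Cq^{-i}|V|$ unit lattice cubes meet $V\cap(S-y)$. Since $M_i\le q^i$, averaging over $x\in V$ and taking expectations proves (4.1).

Next, use $\rho_{i+1}=\kappa_{i+1}*\rho_i$, $\mathbf B_{i+1}\le q\mathbf B_i$ and $e_i^S\le qe_{i+1}^S$. For $x\in z+E_{i+1}$,
$$\begin{aligned}|\rho_{i+1}*X(x)|^2_{\mathbf B_{i+1}}&\le q\Big(\int\kappa_{i+1}(x-y)K_i^S(y)^{1/2}(e_i^S(X))^{1/2}_{y+E_i}\,dy\Big)^2\\&\lesssim q^2(K_i^S)_V\,(e_{i+1}^S(X))_{x+E_{i+1}}.\end{aligned}\tag{4.2}$$

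We now induct on $i$. At $i=1$ we have $\mathbf A_1^S=\mathbf B_1=\mathbf I$, so $K_1^S\lesssim1$. Suppose the bound $q^4$ holds w.o.p. at level $i$. Then Lemma 5, (4.1) and (4.2) give, w.o.p.,
$$\sup_{z+E_{i+1}}K_{i+1}^S\le Cq^2(1+q^{9/2-d})\le q^4.\qquad∎$$

## 5. The variance of a resolvent

**Lemma 7.** *Let $2n_5<j\le J$, and suppose $\mathbb MK_i\lesssim1$ for $1\le i<j$. Let $V$ be an open subset of a translate of $E_j$, and let $0<T\le T_j$. Let $f,f^*$ be deterministic functions on $V$, bounded by $1$ in absolute value. If $u\in H_0^1(V)$ solves $u-T\nabla\cdot a_j\nabla u=f$, then*
$$\operatorname{Var}\int_Vf^*u\lesssim q^{4-\varepsilon n_5}|E_j|^2.$$

**Proof.** Extend all functions by zero outside $V$. For any elliptic field with symmetric part $s$, the solution of such a problem satisfies
$$|u|\le1,\qquad T\int|\nabla u|^2_s\le|V|.\tag{5.1}$$
These are the maximum principle and the energy estimate. Put $k=j-n_5$.

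*Step 1: inserting corridors.* Averaging over shifts of the grid gives a deterministic corridor set $S$ of level $k$ such that
$$T\,\mathbb E\int_S|\nabla u|_{s_j}^2\lesssim q^{-k}|V|.$$
Let $\tilde a=a_j^S$ and let $\tilde u$ be the corresponding solution. Testing the equation for $u-\tilde u$ with itself gives
$$\int|u-\tilde u|^2\le\frac T4\int_S|(a_j-I)\nabla u|^2\le TM_j\int_S|\nabla u|^2_{s_j}.$$
The last step uses $|(p,a_jp)|^2\le2M_j|p|^2_{s_j}$. Since $M_jq^{-k}=q^{-n_5}$,
$$\mathbb E\Big|\int f^*(u-\tilde u)\Big|^2\lesssim q^{-n_5}|E_j|^2.$$
It therefore suffices to bound the variance of $F=\int f^*\tilde u$.

*Step 2: the influence of one tile.* By (A2), the restrictions of $\tilde a$ to the tiles are mutually independent. Resample the tile with center $z$, which lies in $z+E_k$. Denote the new field by $a'$ and the new value of $F$ by $F'$.

Let $v\in H^1_0(V)$ solve $v-T\nabla\cdot(a')^t\nabla v=f^*$. Then $F'=\int fv$, so
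$$F-F'=\int f_0,\qquad f_0=\tilde uf^*-vf,\qquad|f_0|\le2.$$
Consider
$$X=(\nabla(\tilde uv),g),\qquad g=v\,\tilde a\nabla\tilde u-\tilde u\,(a')^t\nabla v.$$
Test the two equations with $\varphi v$ and $\varphi\tilde u$, where $\varphi\in C_c^\infty(\mathbb R^d)$. This shows that, on all of $\mathbb R^d$,
$$\nabla\cdot g=T^{-1}f_0+\nabla v\cdot(\tilde a-a')\nabla\tilde u.$$
Outside the tile the two fields agree. There $X$ is a pair with $\operatorname{div}X=f_0/T$, and
$$|X|^2_{\mathbf A_j^S}=|v\nabla\tilde u+\tilde u\nabla v|^2_{\tilde s}+|v\nabla\tilde u-\tilde u\nabla v|^2_{\tilde s}\le2|\nabla\tilde u|^2_{\tilde s}+2|\nabla v|^2_{s'}.\tag{5.2}$$

Choose a cutoff $\eta_0$ equal to $1$ on $z+3E_k$ and supported in $z+4E_k$, with $\int|\nabla\eta_0|^2_{\bar s_k}\lesssim c_k$. Put $\eta=\rho_k*\eta_0$. Testing the identity for $\nabla\cdot g$ with $1-\eta$ gives
$$F-F'=\int\eta f_0+T\int\nabla\eta_0\cdot\rho_k*\big(g-\bar h_k\nabla(\tilde uv)\big).$$
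The term containing the constant skew matrix $\bar h_k$ integrates to zero, which allowed us to insert it.

For $x\in\operatorname{supp}\nabla\eta_0$, the set $x+E_k$ avoids the tile. By Lemma 6, w.o.p. $K_k^S(x)\le q^4$ for all these $x$. Apply Cauchy–Schwarz, the definition of $K_k^S$, the bound $\mathbf A_k^S\le q^{n_5}\mathbf A_j^S$, and (5.2). Since $c_kT_k=|E_k|$, we get, w.o.p.,
$$|F-F'|^2\lesssim q^4|E_k|^2+q^{4+n_5}c_kT^2\int_{z+5E_k}\big(|\nabla\tilde u|^2_{\tilde s}+|\nabla v|^2_{s'}\big).$$
The exceptional event is harmless, because $|F-F'|\le2|V|$.

*Step 3: summation.* The Efron–Stein inequality states that $\operatorname{Var}F\le\frac12\sum_{\text{tiles}}\mathbb E|F-F'|^2$.

The field $a'$ has the law of $\tilde a$. In expectation we may thus replace the energy of $v$ by that of the adjoint solution for $\tilde a$, which does not depend on the tile.

At most $C|E_j|/|E_k|$ tiles meet $V$, and the sets $z+5E_k$ have bounded overlap. By (5.1) and (3.1),
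$$\frac{\operatorname{Var}F}{|E_j|^2}\lesssim q^4\frac{|E_k|}{|E_j|}+q^{4+n_5}\frac{c_k}{c_j}\lesssim q^{4-\varepsilon n_5}.\qquad∎$$

## 6. Div–curl estimates

Fix $2\le j\le J$, and suppose $\mathbb MK_i\lesssim1$ for $1\le i<j$.

**Normalized coordinates.** Substitute $x=(T_j\bar s_j)^{1/2}\hat x$, and transform vectors by
$$(p,g)\mapsto\big(\bar s_j^{1/2}p,\ \bar s_j^{-1/2}(g-\bar h_jp)\big).$$
This maps pairs to pairs, preserves $\langle\cdot,\cdot\rangle$, and multiplies $\operatorname{div}$ by $T_j^{1/2}$. Each $a_i$ becomes $\bar s_j^{-1/2}(a_i-\bar h_j)\bar s_j^{-1/2}$, and likewise for $\bar a_i$. The time $T_i$ becomes $T_i/T_j$. The quantities $e_i$, $K_i$ and $D_i$ are unchanged.

We keep the same notation, so that now
$$\mathbf B_j=\mathbf I,\qquad T_j=1,\qquad E_j=B_1,\qquad E_i=\{z:|z|^2_{\bar s_i^{-1}}<T_i\}.$$
The lattice cells and the range of dependence now have size $\lesssim q^{-j}$.

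For $0\le i\le j$, put
$$\beta_i=q^{(\min(j,J_0)-i)_+},\qquad\tau_i=T_i^{1/2}\beta_i^{3/2}.$$
Then $\mathbf A_i\le\beta_i\mathbf A_j$ and $\beta_i^{-1}\mathbf I\le\mathbf B_i\le\beta_i\mathbf I$. By (3.1), $\tau_i$ is increasing in $i$, and
$$\tau_i\le q^{-\varepsilon(j-i)},\qquad\tau_i/\beta_i\le q^{-(j-i)},\qquad\tau_i\le q^{-2(j-i)}\ \text{ if }i\ge J_0.\tag{6.1}$$

Let $G$ be the event that $K_i\le q^4$ on $B_2$ for all $1\le i\le j$. It holds w.o.p., by Lemma 6 and a union bound.

For a ball $W\subset B_1$, write
$$\|X\|^2_{W,T}=\int_W\big(|X|^2_{\mathbf A_j}+T|\operatorname{div}X|^2\big),\qquad y_i(X)^2=\beta_i^{-1}\int_W|\rho_i*X|^2_{\mathbf B_i}.$$
The definitions give
$$y_i(X)\le\|\rho_i*X\|_{L^2(W)}\le\beta_iy_i(X),\tag{6.2}$$
$$y_i(X)\le q^2\|X\|_{W+E_i,T}\qquad\text{on }G,\text{ if }T\ge T_i.\tag{6.3}$$
For $i=0$, (6.3) holds because $\mathbf A_0=\mathbf B_0$.

Let $X=(\nabla u,g)$. For $z\in E_{i+1}\subset q^4E_i$ we have
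$$|z\cdot\nabla(\rho_i*u)|\le q^4T_i^{1/2}|\rho_i*X|_{\mathbf B_i}.$$
Hence, if $W_0+E_{i+1}\subset W$,
$$\|\rho_i*u(\cdot+z)-\rho_i*u\|_{L^2(W_0)}\le q^4\tau_iy_i(X)/\beta_i.\tag{6.4}$$
Average over $z$ against $\kappa_{i+1}$ and telescope. If $W_0+E_k\subset W$, this gives
$$\|u-\rho_k*u\|_{L^2(W_0)}\le q^4\sum_{i<k}\tau_iy_i(X)/\beta_i.\tag{6.5}$$

**Lemma 8.** *Let $k<j$, and let $\psi$ be a $C^1$ vector field with $\operatorname{supp}\psi+2E_k\subset W$. For pairs $X=(\nabla u,g)$ and $X'=(\nabla u',g')$, write $y_i=y_i(X)$ and $y_i'=y_i(X')$. Then*
$$\Big|\int u\,\psi\cdot g'\Big|\lesssim q^4\|\psi\|_{C^1}\Big[\sum_{l\le i<k}\tau_ly_ly_i'+\|u\|_{L^2(W)}\Big(\beta_ky'_k+\sum_{i<k}\tau_iy_i'\Big)\Big].$$

**Proof.** With $F=u\psi$,
$$\int F\cdot g'=\int F\cdot\rho_k*g'+\sum_{i<k}\int(F-\kappa_{i+1}*F)\cdot\rho_i*g'.$$
Every $z\in E_{i+1}$ has $|z|\le q^4(T_i\beta_i)^{1/2}=q^4\tau_i/\beta_i$. Combine this with (6.4), (6.5), and $\beta_l\ge\beta_i$ for $l\le i$. We obtain
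$$\|F-\kappa_{i+1}*F\|_{L^2}\lesssim q^4\|\psi\|_{C^1}\beta_i^{-1}\Big(\sum_{l\le i}\tau_ly_l+\tau_i\|u\|_{L^2(W)}\Big).$$
Finally, $\|\rho_i*g'\|_{L^2(W)}\le\beta_iy_i'$ by (6.2). ∎

**Lemma 9.** *Take $W=B_{7/8}$ and put $\mathcal N(X)=\sum_{i<j}\tau_iy_i(X)$. On $G$, all pairs $X,X'$ on $B_1$ satisfy*
$$\Big|\int\rho_j\langle X,X'\rangle\Big|\lesssim q^{14}\big(\mathcal N(X)+\|\operatorname{div}X\|_{L^2(B_1)}\big)\|X'\|_{B_1,1}.$$

**Proof.** Assume $\|X'\|_{B_1,1}=1$. Then $y_i'\le q^2$ and $\mathcal N(X')\lesssim q^2$.

By (3.1), $\beta_{j-1}\le q^4\tau_{j-1}$. Use (6.5) and the Poincaré inequality for $\rho_{j-1}*u$, and do the same for $u'$. After subtracting constants,
$$\|u\|_{L^2(B_{3/4})}\lesssim q^4\mathcal N(X),\qquad\|u'\|_{L^2(B_{3/4})}\lesssim q^6.$$
The kernel $\rho_j$ is supported in $B_{1/2}$ and has $C^2$ norm $\lesssim1$. Integration by parts gives
$$-\int\rho_j\langle X,X'\rangle=\int u\nabla\rho_j\cdot g'+\int u'\nabla\rho_j\cdot g+\int\rho_j(u\operatorname{div}X'+u'\operatorname{div}X).$$
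The last integral is bounded by Cauchy–Schwarz.

To the first two integrals apply Lemma 8 on $B_{3/4}$, with $k=j-1$. The double sums are $\lesssim q^2\mathcal N(X)$, because $\tau_ly_ly_i'\le q^2\tau_ly_l$ and $\tau_ly_l'y_i\le q^2\tau_iy_i$ for $l\le i$. The other terms in the brackets are $\lesssim q^{10}\mathcal N(X)$. ∎

## 7. Proof of Proposition 4

For $j\le2n_5$ we have $\Delta_j=0$. Let $j>2n_5$, and assume the proposition at all lower levels. We use the coordinates of Section 6 and drop the index $j$ from $a_j$, $s_j$, $\mathbf A_j$ and $Y^j_P$. Put
$$r=q^{-n_2},\qquad k=j-n_3,\qquad T=T_k\ge q^{-7n_3}.$$

Fix $|p|=1$. Let $\phi$ be the stationary solution, given by Lax–Milgram, of
$$\phi-T\nabla\cdot a(p+\nabla\phi)=0.$$
Set
$$X=(p+\nabla\phi,\ a(p+\nabla\phi)),\qquad P=\mathbb MX=(p,\bar g).$$
Then $\mathbb M\phi=0$ and $\operatorname{div}X=\phi/T$. Testing the equation with $\phi$ gives
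$$\mathbb M|X|^2_{\mathbf A}=\mathbb M\langle X,X\rangle\le2p\cdot\bar g.\tag{7.1}$$

Testing with $\phi$ times a slowly decaying exponential weight bounds the $H^1$ norm of $\phi$ on unit balls by $q^{O(1)}$, almost surely. The complement of $G$, or of a translate of $G$, therefore contributes negligibly to the expectations in Steps 1–4.

**Step 1: $\phi$ is local.** For a point $x$, let $f_x=p\cdot(\,\cdot-x)$. Let $u^x\in H_0^1(B_r(x))$ solve $u^x-T\nabla\cdot a\nabla u^x=f_x$, and put $X^x=(\nabla u^x,a\nabla u^x)$.

The function $w=f_x+\phi-u^x$ solves $w=T\nabla\cdot a\nabla w$ in $B_r(x)$. The pair $Z=X-X^x$ satisfies
$$\|Z\|^2_{W,T}=\int_W\big(2|\nabla w|_s^2+w^2/T\big).$$

Fix an integer $b$, and divide $[r/2,r]$ into $b$ equal intervals. Let $B\subset B'$ be balls centered at $x$ with consecutive radii. Let $\eta$ be a cutoff equal to $1$ on $B$ and supported halfway to $\partial B'$. Test the equation with $\eta w$, and apply Lemma 8 and (6.3).

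Here $E_k\subset B_{q^{-n_3}}$ is much smaller than the gap between the balls. Also $\|w\|_{L^2(B')}\le T^{1/2}\|Z\|_{B',T}$ and $T^{1/2}\beta_k\le\tau_k$. Thus, w.o.p.,
$$\|Z\|^2_{B,T}\le2\Big|\int w\nabla\eta\cdot a\nabla w\Big|\le C_b\,q^8r^{-2}\tau_k\|Z\|^2_{B',T}\le C_b\,q^{-1}\|Z\|^2_{B',T}.$$
The last step uses $8+2n_2-\varepsilon n_3\le-1$. Iterating $b$ times, with $b$ arbitrary, shows that
$$\mathbb E\|X-X^x\|^2_{B_{r/2}(x),T}\ \text{ is negligible}.\tag{7.2}$$

**Step 2: $\phi$ is small.** Put $l=j-n_4$. The variable $\rho_l*\phi(x)$ has mean zero. By (7.2) and the evenness of $\rho_l$, it differs negligibly in mean square from $\rho_l*u^x(x)$. Since $\|\rho_l\|_\infty\lesssim q^{4dn_4}$, Lemma 7 gives
$$\mathbb E|\rho_l*\phi(x)|^2\lesssim q^{8dn_4+4-\varepsilon n_5}\le q^{-n_4}.$$

By (5.1) and (7.2), $\mathbb E\|X\|^2_{B_{r/2},T}\lesssim|B_r|/T$. Apply (6.5) to $f_0+\phi$, with $W_0=B_{r/8}$ and $W=B_{r/4}$. Together with (6.1) and (6.3), this gives
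$$\mathbb M|\phi-\rho_l*\phi|^2\lesssim q^{12-2n_4}/T\le q^{-n_4}.$$
Therefore
$$\mathbb M|\operatorname{div}X|^2\lesssim q^{14n_3-n_4}\le q^{-300}.\tag{7.3}$$

The bound $K_j\le q^4$ on $G$, together with (7.1) and (7.3), now yields
$$|P|^2\le\mathbb E|\rho_j*X(0)|^2\lesssim q^4(|P|+1).$$
Hence
$$|P|+\mathbb Me_j(X)\lesssim q^4.\tag{7.4}$$

**Step 3: averages of $X$ concentrate.** Put $i=j-n_2-1$, so that $E_i\subset B_{r/q}$. By (7.4) and the bound on $K_i$,
$$\mathbb E|\rho_i*X(x)|^2\lesssim\beta_i^2q^8\le q^{2n_2+10}.$$
By (7.2), we may replace $\rho_i*X(x)$ by $\rho_i*X^x(x)$ with negligible error. The latter variables are independent at points more than $3r$ apart.

For $j-n_1\le l\le j$, write $\rho_l=\nu*\rho_i$, where $\nu$ is a probability density with $\|\nu\|_\infty\lesssim q^{4dn_1}$. Integrating the covariances and using $d\ge3$ gives
$$\mathbb E|\rho_l*X(x)-P|^2\lesssim q^{4dn_1}r^dq^{2n_2+10}\le q^{4dn_1+10-n_2}\le q^{-300}.\tag{7.5}$$

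**Step 4: the defect of $X$.** Apply Lemma 9 to the pair $X-P$.

For $i<j-n_1$ we have $\tau_i\le q^{-300}$ and, on $G$,
$$y_i(X-P)\lesssim q^2\|X\|_{B_1,1}+|P|.$$
By (7.4), the right side has $L^2(\mathbb P)$ norm $\lesssim q^4$. For $i\ge j-n_1$, use (6.2) and (7.5). Including (7.3), we obtain, at every base point $x$,
$$\big(\mathbb ED_j(X;x)\big)^{1/2}\lesssim q^{14}(q^{-296}+q^{-150})\lesssim q^{-100}.\tag{7.6}$$

**Step 5: passage to the corrector.** By (7.6), every stationary solenoidal pair $X'$ satisfies
$$|\mathbb M\langle X-P,X'\rangle|\lesssim q^{-100}(\mathbb M|X'|^2_{\mathbf A})^{1/2}.$$
Recall that $\bar a=I$ in the present coordinates.

First take $X'=Y_{(e,-e)}$. It has the form $(\nabla u^*,-a^t\nabla u^*)$, so $\langle X,X'\rangle=0$ pointwise. It follows that $|\bar g-p|\lesssim q^{-100}$.

Next take $X'=Y:=Y_{(p,p)}$. By (7.1),
$$\begin{aligned}\mathbb M|X-Y|^2_{\mathbf A}&=\mathbb M\langle X-Y,X-Y\rangle\\&\le2p\cdot\bar g-2(1+p\cdot\bar g)+2+Cq^{-100}=Cq^{-100}.\end{aligned}$$
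Lemma 6 gives $\mathbb MK_j\lesssim q^4$. Applying (3.2) to $X-Y$ and using (7.6), we conclude that $\mathbb MD_j(Y_{(p,p)})\lesssim q^{-100}$.

Replacing the original field by its transpose corresponds to $(p,g)\mapsto(p,-g)$. It preserves all the $E_i$ and $K_i$. So the same bound holds for $Y_{(p,-p)}$, and linearity gives $\Delta_j\lesssim q^{-50}$. ∎

## 8. From ellipsoids to cubes

Return to the original coordinates. Let $U=\square_m$ and $|P|_{\mathbf B}=1$, and let $Y=Y_P$ be the corrector of $\mathbf A$.

For $1\le i\le J$, let $D_i^*(x)$ be the least constant such that all solenoidal pairs $X$ satisfy
$$|\rho_i*\langle Y-P,X\rangle(x)|^2\le D_i^*(x)\,(|X|^2_{\mathbf A})_{x+E_i}.$$
Put $D_0^*=|Y-P|^2_{\mathbf A}$.

For $1\le i<J_0$ we have $\mathbf A_i\le q^{J_0-i}\mathbf A$ and $\mathbf B_i\le q^{J_0-i}\mathbf B$. Hence
$$D_i^*(x)\lesssim(|Y|^2_{\mathbf A})_{x+E_i}+q^{2(J_0-i)}K_i(x).$$
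Also $\mathbb MD_0^*\lesssim M^2\le q^{2J_0}$. Proposition 4 therefore gives
$$\mathbb MD_i^*\lesssim q^{2(J_0-i)}\quad(i<J_0),\qquad\mathbb MD_i^*\le\Delta_i^2\quad(i\ge J_0).\tag{8.1}$$

Let $U_0=U$, and let $U_i=\{x\in U:\operatorname{dist}(x,\partial U)>2\ell_i\}$ for $i\ge1$. Since $\ell_{J+1}=L$, the set $U_{J+1}$ is empty. Put
$$\theta_i=\mathbf 1_{U_i}-\kappa_{i+1}*\mathbf 1_{U_{i+1}}.$$
Then $0\le\theta_i\le\mathbf 1_{U_i}$, and $\theta_i$ is supported within distance $3\ell_{i+1}$ of $\partial U$. Telescoping gives
$$\mathbf 1_U=\sum_{i=0}^J\rho_i*\theta_i.$$

Insert this identity into the definition of $D_P(U)$. Since $U_i+E_i\subset U$ for $i\ge1$, Cauchy–Schwarz yields $D_P(U)\lesssim\sum_i(\theta_iD_i^*)_U$. Thus
$$\mathbb ED_P(U)\lesssim\sum_{i=0}^J\frac{\ell_{i+1}}L\,\mathbb MD_i^*.\tag{8.2}$$

Our parameters satisfy
$$\ell_{i+1}\le q^{2i+2}L^{\varepsilon/2},\qquad q^{2J_0+74}\le M^2q^{4n_5+76}\le M^2L^{\varepsilon/2}.\tag{8.3}$$
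Combining (8.1)–(8.3) with Proposition 4, we find $\alpha(d,\varepsilon)>0$ such that
$$\mathbb ED_P(\square_m)\lesssim M^2L^{\varepsilon-1}+L^{-\alpha}\qquad\text{whenever }L=3^m\ge M^2.\tag{8.4}$$
This already gives the entry length $C(\sigma,d,\delta)\Pi^{1+\delta}$. It remains to remove the term $L^{-\alpha}$.

## 9. The rate

Put $J_1=J_0+20$.

**Lemma 10.** *For $J_1\le j\le J$ we have $\Delta_j\lesssim q^{16-2(j-J_1)}$.*

**Proof.** At levels $i\ge J_0$ we have $\mathbf A_i=\mathbf A$ and $|E_i|/|E_{i+1}|\le q^{-6}$. The normalized coordinates at these levels differ only by dilations. From Step 2 onward we use them, so that $\mathbf B=\mathbf I$. Throughout, $|P|_{\mathbf B}=1$.

*Step 1: exceptional events.* Let $\mathcal B$ be an event of negligible probability. Let $U'$ be a triadic cube centered at the origin, with side $L'\ge L$. Average over the unit cells of $U'$, using stationarity and (2.3). This gives
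$$\mathbb E\big[\mathbf 1_{\mathcal B}(|Y_P|^2_{\mathbf A})_{\square_0}\big]\le2\,\mathbb ED_P(U')+2M^2|U'|\,\mathbb P[\mathcal B].$$
Apply (8.4) to $U'$, with $L'$ comparable to an arbitrarily large fixed power of $q$. It follows that the left side is negligible. We may therefore discard exceptional events in the energy estimates below.

*Step 2: harmonic pairs.* For $i\ge J_0$, let $H_i(x)$ be the least constant such that all harmonic pairs $Z$ on $x+E_i$ satisfy
$$|\rho_i*((\mathbf A-\mathbf I)Z)(x)|^2\le H_i(x)\,(|Z|^2_{\mathbf A})_{x+E_i}.$$
It depends only on $a|_{x+E_i}$. Applying the definition of $K_i$ to $Z$ and $\mathbf R\mathbf AZ$ gives $H_i\le4K_i$.

The pointwise identity
$$P\cdot(\mathbf A-\mathbf I)Z=\langle Y_{\mathbf RP}-\mathbf RP,Z\rangle-\langle Y_P-P,\mathbf R\mathbf AZ\rangle$$
shows that $\mathbb MH_i\lesssim\Delta_i^2\lesssim q^{-100}$. As in (4.2),
$$\sup_{z+E_{i+1}}H_{i+1}\lesssim(H_i)_{z+2E_{i+1}}.$$
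By Lemma 5, a bound $b$ that holds w.o.p. at level $i$ improves to $C(q^{-100}+q^{-11/2}b)$ at level $i+1$. Start from $b=4q^4$ at level $J_0$. After twenty steps we obtain
$$H_i(x)\lesssim q^{-100}\quad\text{w.o.p., for }J_1\le i\le J.\tag{9.1}$$

*Step 3: locality of the corrector.* Fix $i\ge J_1$ and a point $x$, and let $V=x+(8J+1)E_i$. Let $\tilde a$ be a conditionally independent copy of $a$ given $a|_V$. Then $Z=Y_P-\tilde Y_P$ is harmonic in $V$. There,
$$|Z|^2_{\mathbf A}=\langle Y_P-P,\mathbf R\mathbf AZ\rangle-\langle\tilde Y_P-P,\mathbf R\mathbf AZ\rangle.$$

Put $F(t)=|E_i|^{-1}\mathbb E\int_{x+tE_i}|Z|^2_{\mathbf A}$. Convolve the last identity with $\rho_i$ and integrate over $x+tE_i$. For $2\le t\le8J$, the definition of $\Delta_i$ gives
$$F(t-1)\le C\Delta_iF(t+1)^{1/2}\le C^2q\Delta_i^2+q^{-1}F(t+1).$$
Since $F(8J+1)\lesssim1$, iterating $4J$ times yields
$$F(1)\lesssim q\Delta_i^2+q^{-4J}.\tag{9.2}$$

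*Step 4: a recursion.* Summing over the standard basis of $\mathbb R^{2d}$, define
$$\omega_i^2=\sum_P\mathbb M|\rho_i*Y_P-P|^2.$$
Put
$$\Xi_P=(\mathbf A-\mathbf I)Y_P=\mathbf R(Y_{\mathbf RP}-\mathbf RP)-(Y_P-P).$$
By (2.1), the two terms on the right are orthogonal after convolution. Hence $\sum_P\mathbb M|\rho_i*\Xi_P|^2=2\omega_i^2$.

Let $\Phi(x)$ be the conditional expectation of $\rho_i*\Xi_P(x)$ given $a|_V$, with $V$ as in Step 3. Jensen's inequality, (9.1) and (9.2) give
$$\mathbb E|\rho_i*\Xi_P(x)-\Phi(x)|^2\le\mathbb E\big[H_i(x)(|Z|^2_{\mathbf A})_{x+E_i}\big]\lesssim q^{-99}\Delta_i^2+q^{-4J}.$$

The variables $\Phi(x)$ are centered. Moreover, $\Phi(x)$ and $\Phi(x')$ are independent unless $x-x'\in CE_i$. Thus
$$\mathbb E|\kappa_{i+1}*\Phi(x)|^2\lesssim\frac{|E_i|}{|E_{i+1}|}\,\omega_i^2\le q^{-6}\omega_i^2.$$
Combining the last two estimates gives
$$\omega_{i+1}\lesssim q^{-3}\omega_i+q^{-49}\Delta_i+q^{-2J}.\tag{9.3}$$

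*Step 5: induction.* By Lemma 6, $\omega_{J_1}\lesssim q^2$. Suppose that
$$\omega_i\lesssim q^{2-2(i-J_1)}\qquad(J_1\le i\le j).$$
Apply Lemma 9 to $Y_P-P$. Use (6.3) for $i<J_1$ and (6.2) for $i\ge J_1$. By (6.1) and the monotonicity of $\tau_i$,
$$\Delta_j\lesssim q^{14}\Big(q^{2-2(j-J_1)}+\sum_{J_1\le i<j}q^{-2(j-i)}\omega_i\Big)\lesssim q^{16-2(j-J_1)}.$$
Now (9.3) gives $\omega_{j+1}\lesssim q^{-2(j-J_1)}$, which closes the induction. ∎

**Proof of Proposition 3.** By (8.1), Proposition 4 and Lemma 10,
$$\mathbb MD_i^*\lesssim q^{72+2(J_0-i)}\qquad(0\le i\le J).$$
Inserting this into (8.2) and using (8.3), we get
$$\mathbb ED_P(U)\lesssim q^{2J_0+74}L^{\varepsilon/2-1}\le M^2L^{\varepsilon-1}.$$
The identity (2.2) completes the proof of Proposition 3, and with it the proof of Theorem 1. ∎

## 10. Proof of Theorem 2

Let $a=\Pi I$ on the inclusions $z+\frac12e_d+(-\frac14,\frac14)^d$, $z\in\mathbb Z^d$, and let $a=I$ elsewhere. This deterministic periodic field satisfies (A1)–(A3).

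There is a fixed smooth function, equal to $x_1$ plus a periodic function, that is constant on each inclusion. Hence $\bar a_{11}\le C(d)$. Let $\bar u$ be $x_1$ plus its periodic corrector. On each inclusion,
$$\int|\nabla\bar u|^2\le C/\Pi.$$

Let $u$ be the $a$-harmonic function in $U=\square_m$ with boundary values $x_1$, and put $L=3^m$. The top face of $U$ bisects $L^{d-1}$ inclusions. On each half-inclusion inside $U$, the trace and Poincaré inequalities give $\int|\nabla u|^2\ge c(d)$. For $\Pi\ge\Pi_0(d)$, it follows that
$$(|\nabla u-\nabla\bar u|_a^2)_U\ge c\,\Pi/L.$$

Since $a$ is symmetric, $\mathsf k=0$ and $\mathsf s_{11}=(|\nabla u|^2_a)_U$. The cube $U$ is a union of periods, and $u-x_1\in H_0^1(U)$. Therefore
$$(\nabla u\cdot a\nabla\bar u)_U=(|\nabla\bar u|_a^2)_U=\bar a_{11},$$
and so $\mathsf s_{11}-\bar a_{11}\ge c\,\Pi/L$.

Finally, (2.2) gives $\mathsf s_*\le\bar a$. We conclude that
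$$\Theta_m\ge\frac{\mathsf s_{11}}{\bar a_{11}}\ge1+c(d)\,\Pi\,3^{-m}.\qquad∎$$
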